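\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Legendre polynomials: Their irreducibility and Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Legendre polynomials, Stieltjes' conjecture, K\"ahler differentials, ultraspherical polynomials, product formula, Galois groups}

\begin{abstract}
We prove the conjecture, made by Stieltjes in 1890, that the Legendre polynomials $P_{2m}(c)$ and $P_{2m+1}(c)/c$ are irreducible over $\mathbb Q$ for all $m\geq 1$, and we show that their Galois group is the full wreath product $C_2\wr S_m$. The proof estimates at every place a number obtained by reducing $t^n\,dt/u$ modulo exact forms on the curve $u^2=t^2-2ct+1$.
\end{abstract}

\maketitle

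\section{Introduction}
In this paper we determine how the Legendre polynomials $P_n(c)$ factor over the rational numbers. In a letter to Hermite of 1890 (see \cite{St}), Stieltjes conjectured that $P_{2m}(c)$ and $P_{2m+1}(c)/c$ are irreducible for every $m\geq1$. We prove this in Theorem~\ref{main}. It follows that two different Legendre polynomials have no common zero other than $0$, a weaker assertion which also goes back to Stieltjes (see \cite{MW}). We then prove two further results. The derivative of order $r$ of $P_n$, which is an ultraspherical polynomial, is irreducible apart from a possible factor $c$ whenever $r\leq n/(250\log n)$ (Theorem~\ref{ultra}). The Galois group of $P_n$ is $C_2\wr S_{\lfloor n/2\rfloor}$ for every $n\geq 2$, as conjectured by Cullinan and Hajir (Theorem~\ref{galois}).

J. B. Holt \cite{Ho}, H. Ille \cite{Il} and J. H. Wahab \cite{Wa} proved irreducibility for degrees of special shape, for instance when $n$ is very close to a prime or is a power of $2$. Their arguments rest on congruences and on criteria of Eisenstein and Newton polygon type. A prime near $n$ gives an irreducible factor of degree nearly $n$, and the difficulty is to exclude a complementary factor of small degree. As far as we know, this had not been done even for a set of degrees of positive density. J. Cullinan and F. Hajir \cite{CH} survey these results. Assuming Stieltjes' conjecture, they use tamely ramified primes to show that the Galois group is large in many degrees, and our proof of Theorem~\ref{galois} builds on that idea.

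Our derivation of the generating functions in Section 2 follows the method by which B. Cox and V. Futorny \cite{CF}, following M. Bremner \cite{Brem}, computed the universal central extension of the DJKM algebra. They reduce K\"ahler differentials on a curve modulo exact forms, turn the resulting recursion into a first order differential equation for a generating function, and solve it for each choice of initial conditions (see \cite{Sa} for a recent development involving Legendre polynomials). On the curve $u^2=t^2-2ct+1$ this procedure gives two families of polynomials. The first is $P_n$, whose zeros are the values of $c$ for which $t^n\,dt/u$ is exact. The second, $V_n$, records a value of the primitive. At a zero of $P_n$ the number $V_n$ is nonzero, it is very small at each finite place where the zero is not integral, and the generating functions control it at the other finite places. The product formula then excludes all factors of degree at most $n/6$ other than $c$.

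The identities in Section 2 are classical, and what we add is their use at the zeros of $P_n$. The denominators of $V_n$ play a similar part in the irrationality proofs of K. Alladi and M. L. Robinson \cite{AR}, and estimating a Pad\'e remainder at all places is familiar from E. Bombieri's work on $G$-functions \cite{Bo}. The explicit estimates for primes that we need are stated where they are used. Only Theorem~\ref{galois} depends, through \cite{Jo}, on the classification of finite simple groups.

\section{K\"ahler Differentials and Legendre Polynomials}
Let $c$ be an indeterminate and $R=\mathbb Q(c)[t,u\,|\,u^2=t^2-2ct+1]$. The curve is smooth, so $dt/u$ belongs to the module $\Omega_R^1$ of K\"ahler differentials. From $u\,du=(t-c)\,dt$ we get for $n\geq0$
$$
d(t^nu)=\left((n+1)t^{n+1}-(2n+1)ct^n+nt^{n-1}\right)\frac{dt}{u}.
$$
Thus the classes of $t^n\,dt/u$ in $\Omega^1_R/dR$ obey the recursion
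\begin{equation}\label{rec}
(n+1)Y_{n+1}=(2n+1)cY_n-nY_{n-1},\qquad n\geq1.
\end{equation}
The Legendre polynomials are its solution with $P_0=1$, $P_1=c$. If we keep the exact terms, induction gives
$$
t^n\frac{dt}{u}=P_n(c)\frac{dt}{u}+d(H_nu),
$$
where $H_0=0$ and $(n+1)H_{n+1}=(2n+1)cH_n-nH_{n-1}+t^n$. Let $V_n=2H_n|_{t=0}$ be the difference of the values of $H_nu$ at the points $(t,u)=(0,\pm1)$. It is the solution of \eqref{rec} with $V_0=0$, $V_1=2$.

For any solution of \eqref{rec} the series $Y(z)=\sum_{n\geq0}Y_nz^n$ satisfies
$$
(1-2cz+z^2)\frac{dY}{dz}+(z-c)Y=Y_1-cY_0.
$$
After division by $\sqrt{1-2cz+z^2}$ the left side is the derivative of $Y\sqrt{1-2cz+z^2}$. Our two initial conditions therefore give
\begin{equation}\label{gen}
G(z):=\sum_{n\geq0}P_nz^n=\frac1{\sqrt{1-2cz+z^2}},\qquad
\sum_{n\geq0}V_nz^n=2G(z)\int_0^zG(t)\,dt.
\end{equation}

From now on we put
$$
c=2x-1,\qquad w=x(x-1),\qquad f_n(x)=P_n(2x-1).
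$$
We regard $V_n$ as a polynomial in $x$, and derivatives are taken with respect to $x$ unless another variable is shown. Recall from \cite{Sz} that
\begin{equation}\label{coef}
f_n=\sum_{j=0}^n(-1)^{n-j}\frac{(n+j)!}{(n-j)!\,j!^2}\,x^j\in\mathbb Z[x],\qquad (wf_n')'=n(n+1)f_n,
\end{equation}
that $|f_n|\leq f_n(1)=1$ on $[0,1]$, and that $f_n$ is orthogonal on $[0,1]$ to all polynomials of lower degree. The zeros of $f_n$, and hence those of $f_n^{(r)}$ for $r<n$, are simple and lie in $(0,1)$. We write $D_n=\operatorname{lcm}(1,\dots,n)$, with $D_0=1$.

The next lemma consists of a consequence of Christoffel's formula for $V_n$ and a case of Schur's congruence.

\begin{lem}[cf. \cite{AR}, \cite{Wa}]\label{arith}
One has $D_nV_n\in\mathbb Z[x]$, and $|V_n|\leq 2n$ on $[0,1]$. If $p$ is an odd prime and $0\leq b<p$, then
\begin{equation}\label{schur}
f_{p+b}\equiv(2x-1)^pf_b\mod p\,\mathbb Z[x].
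\end{equation}
\end{lem}
\begin{proof}
By \eqref{gen} we have $V_n=2\sum_{j=1}^nf_{j-1}f_{n-j}/j$, which gives the first two assertions. In $\mathbb Z[x][[z]]$ we also have
$$
G=(1-2cz+z^2)^{(p-1)/2}G^p\equiv(1-2cz+z^2)^{(p-1)/2}(1+c^pz^p)\mod (p,z^{2p}).
$$
The first factor on the right has degree $p-1$ in $z$. Comparing the coefficients of $z^b$ and $z^{p+b}$ gives \eqref{schur}.
\end{proof}

To describe $V_n$ near $x=\infty$, define in $\mathbb Q((1/x))$
$$
\Lambda=\log\frac{x}{x-1}=\sum_{j\geq1}\frac{x^{-j}}{j},\qquad \rho_n=f_n\Lambda-V_n.
$$
For $n,r\geq0$ set
\begin{equation}\label{defU}
U_{n,r}=w^r\left(\rho_n^{(r)}-f_n^{(r)}\Lambda\right),\qquad E_{n,r}=\prod_{i=0}^{r-1}(n-i)(n+i+1).
\end{equation}
Stieltjes' conjecture concerns the case $r=0$, where $U_{n,0}=-V_n$ and $E_{n,0}=1$.

\begin{lem}\label{pade}
One has
\begin{equation}\label{rem}
\rho_n=\sum_{j\geq n}a_{n,j}x^{-j-1}\quad\text{with}\quad D_{n+j+1}a_{n,j}\in\mathbb Z.
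\end{equation}
Moreover $D_nU_{n,r}\in\mathbb Z[x]$, and
\begin{equation}\label{wr}
wf_n^{(r+1)}U_{n,r}-f_n^{(r)}U_{n,r+1}=(-1)^rE_{n,r}.
\end{equation}
\end{lem}
\begin{proof}
We first check that
\begin{equation}\label{intV}
V_n(x)=\int_0^1\frac{f_n(x)-f_n(y)}{x-y}\,dy.
\end{equation}
This is true for $n=0,1$. The difference quotient of $(2x-1)f_n$ is $2x-1$ times that of $f_n$, plus $2f_n(y)$. As $\int_0^1f_n(y)\,dy=0$ for $n\geq1$, the right side of \eqref{intV} satisfies \eqref{rec}, and \eqref{intV} follows. Hence $\rho_n=\int_0^1f_n(y)(x-y)^{-1}dy$, and the coefficient of $x^{-j-1}$ in $\rho_n$ is $\int_0^1y^jf_n(y)\,dy$. This proves \eqref{rem}.

The Leibniz rule gives
\begin{equation}\label{leib}
U_{n,r}=\sum_{h=1}^r\binom rhf_n^{(r-h)}w^r\Lambda^{(h)}-w^rV_n^{(r)},
\end{equation}
where $\Lambda^{(h)}=(-1)^{h-1}(h-1)!\,(x^{-h}-(x-1)^{-h})$. So $D_nU_{n,r}\in\mathbb Z[x]$ by Lemma~\ref{arith}.

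Since $w\Lambda'=-1$, the series $(w\rho_n')'-n(n+1)\rho_n$ is a polynomial by \eqref{coef}. It is $O(1/x)$, so it vanishes. Thus both $y=f_n$ and $y=\rho_n$ satisfy
$$
wy^{(i+2)}+(i+1)w'y^{(i+1)}=(n-i)(n+i+1)y^{(i)},\qquad i\geq0.
$$
Put $W_i=f_n^{(i+1)}\rho_n^{(i)}-f_n^{(i)}\rho_n^{(i+1)}$. These equations show that $wW_0$ is constant and that $wW_{i+1}=-(n-i)(n+i+1)W_i$. Evaluating $wW_0=f_n^2-w(f_n'V_n-f_nV_n')$ at $x=1$ gives $wW_0=1$. Therefore $w^{r+1}W_r=(-1)^rE_{n,r}$, which is \eqref{wr}.
\end{proof}

\section{Description of the primitive at the zeros of an irreducible factor}
Throughout this section $n\geq12$ and $0\leq r<n$. Let $F\in\mathbb Z[x]$ be an irreducible factor of $f_n^{(r)}$ with coprime coefficients, of degree $d\geq1$ and with leading coefficient $L>0$. We assume that $F\neq 2x-1$. Sums and products over $\xi$ are taken over the $d$ zeros of $F$. Write $U=U_{n,r}$ and $E=E_{n,r}$, and set
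$$
N=\prod_\xi U(\xi),\qquad B=|2^dF(1/2)|=\Big|L\prod_\xi(2\xi-1)\Big|,
$$
$$
M=M(n)=2\prod_{p\leq n/2}p^{\lfloor\log_pn\rfloor},
$$
where $p$ runs over primes. Then $B$, $E$ and $M$ are positive integers. By \eqref{wr},
\begin{equation}\label{atroot}
w(\xi)f_n^{(r+1)}(\xi)U(\xi)=(-1)^rE,
\end{equation}
so $N$ is a nonzero rational number.

Fix a prime $p$, let $v$ be the valuation of $\overline{\mathbb Q}_p$ with $v(p)=1$, and take the zeros $\xi$ in $\overline{\mathbb Q}_p$. Put $\sigma(\xi)=\max(0,-v(\xi))$. Gauss's lemma gives
\begin{equation}\label{gauss}
\sum_\xi\sigma(\xi)=v(L).
\end{equation}
In the first three cases below we prove that every zero satisfies
\begin{equation}\label{local}
v(U(\xi))\geq(n+1-r-d)\,\sigma(\xi)-v(BEM).
\end{equation}
The fourth case deals with the real place.

\subsection{Polar Case 1}
Suppose that $\sigma=\sigma(\xi)>0$. Since $\xi$ has degree at most $d$ over $\mathbb Q_p$, we have $\sigma\geq1/d$. The series $\Lambda$ and $\rho_n^{(r)}$ converge at $\xi$, and $f_n^{(r)}(\xi)=0$, so \eqref{defU} gives $U(\xi)=w(\xi)^r\rho_n^{(r)}(\xi)$. As $v(w(\xi))=-2\sigma$, we obtain from \eqref{rem}, with $j=n+i$,
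\begin{equation}\label{polar}
v(U(\xi))\geq\min_{i\geq0}\left((n+1-r+i)\sigma-\lfloor\log_p(2n+1+i)\rfloor\right).
\end{equation}

Let $\mu=v(M)$. We claim that $p^{\mu+2}>3n$. If $p\leq n/2$ is odd, then $p^{\mu+1}>n$. If $p=2$, then $2^\mu>n$. If $p>n/2$, then $p^2>n^2/4\geq3n$. The claim follows in each case. With $h=\lfloor i/d\rfloor$ we now have
$$
2n+1+i\leq2n+(h+1)d\leq(h+3)n\leq 2^h\cdot3n<p^{\mu+2+h}.
$$
Hence $\lfloor\log_p(2n+1+i)\rfloor\leq\mu+1+h\leq\mu+(d+i)\sigma$. Substituting this in \eqref{polar} gives \eqref{local}.

\subsection{Integral Case 2}
Suppose that $\sigma(\xi)=0$, and that $p\leq n/2$, or $p>n$, or $p\mid BE$. By Lemma~\ref{pade},
$$
v(U(\xi))\geq-v(D_n)=-\lfloor\log_pn\rfloor.
$$
The integer $\lfloor\log_pn\rfloor$ is at most $v(M)$ for $p\leq n/2$, equals $1$ for $n/2<p\leq n$, and equals $0$ for $p>n$. So \eqref{local} holds.

\subsection{Integral Case 3}
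Suppose that $\sigma(\xi)=0$, that $n/2<p\leq n$, and that $p\nmid BE$. By \eqref{gauss},
$$
0=v(B)=\sum_{F(\eta)=0}\left(\sigma(\eta)+v(2\eta-1)\right).
$$
Every summand is nonnegative, so $2\xi-1$ is a unit. Write $n=p+b$, where $0\leq b<p$. Differentiating \eqref{schur} gives
$$
f_n^{(i)}\equiv(2x-1)^pf_b^{(i)}\mod p\,\mathbb Z[x],\qquad i\geq0.
$$
With $i=r$ this shows that $v(f_b^{(r)}(\xi))>0$.

Now evaluate \eqref{wr} at $\xi$, with $b$ in place of $n$. The polynomials $U_{b,r}$ and $U_{b,r+1}$ have $p$-integral coefficients because $b<p$, and $E_{b,r}\equiv E\not\equiv0$ modulo $p$. Hence $w(\xi)f_b^{(r+1)}(\xi)$ is a unit. By the congruence with $i=r+1$, so is $w(\xi)f_n^{(r+1)}(\xi)$. Then $U(\xi)$ is a unit by \eqref{atroot}, and \eqref{local} holds.

\subsection{Real Case 4}
Summing \eqref{local} over $\xi$ for every prime $p$, and using \eqref{gauss}, we find that $N(BEM)^d/L^{n+1-r-d}$ is an integer. It is not zero, so
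\begin{equation}\label{product}
L^{n+1-r-d}\leq|N|\,(BEM)^d.
\end{equation}
To bound $|N|$ we now take the zeros $\xi$ in $(0,1)$.

Let $r=0$. By \eqref{intV} we have $V_n(\xi)=\lambda_\xi f_n'(\xi)$, where $\lambda_\xi$ is the weight of the node $\xi$ in the Gauss quadrature formula on $[0,1]$. These weights are positive and have sum $1$ (see \cite[\S3.4]{Sz}). Equation \eqref{atroot} reads $\xi(1-\xi)f_n'(\xi)V_n(\xi)=1$, and therefore
$$
\xi(1-\xi)V_n(\xi)^2=\lambda_\xi\leq1.
$$
Since $\prod_\xi\xi(1-\xi)=|F(0)F(1)|/L^2\geq L^{-2}$, we get $|N|\leq L$. Thus \eqref{product} gives
\begin{equation}\label{key0}
L^{n-d}\leq(BM)^d\qquad\text{for }r=0.
\end{equation}

Let $r\geq1$. Markov's inequality says that $\max|g'|\leq2n^2\max|g|$ on $[0,1]$ when $\deg g\leq n$. For $1\leq h\leq r$ we have $\binom rh|w^r\Lambda^{(h)}|\leq2\binom rh(h-1)!\leq2n^h$ on $[0,1]$. So \eqref{leib} and Lemma~\ref{arith} give
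$$
|U(\xi)|\leq\sum_{h=1}^r2n^h(2n^2)^{r-h}+2n(2n^2)^r\leq(2+2n)(2n^2)^r\leq(2n^2)^{2r}.
$$
Also $E\leq(2n^2)^r$ and $(2n^2)^3\leq n^7$. Thus \eqref{product} gives
\begin{equation}\label{keyr}
L^{n+1-r-d}\leq(BMn^{7r})^d\qquad\text{for }r\geq1.
\end{equation}

\section{Main result}
We begin by showing that \eqref{key0} and \eqref{keyr} cannot hold when $d$ is small. Let $\theta$ and $\psi$ be Chebyshev's functions. We use the bound $\theta(y)\leq\psi(y)<1.04\,y$ for $y>0$ of Rosser and Schoenfeld \cite[Theorem 12]{RS}.

\begin{lem}\label{sizeM}
For $n\geq12$ one has $\log M(n)<2n/3$.
\end{lem}
\begin{proof}
For $p\leq n/2$ the difference $\lfloor\log_pn\rfloor-\lfloor\log_p(n/2)\rfloor$ is at most $1$, and it vanishes if $p>\sqrt n$. Hence
$$
\log M(n)\leq\log2+\psi(n/2)+\theta(\sqrt n)<0.7+0.52\,n+1.04\sqrt n,
$$
which is less than $2n/3$ for $n\geq62$. Since $M(n)$ is nondecreasing, the following table covers the remaining values.
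$$
\begin{array}{c|l|c|c}
[n_0,n_1]&M(n_1)&\log M(n_1)<&2n_0/3\geq\\ \hline
{[12,13]}&2^4\cdot3^2\cdot5&6.6&8\\
{[14,21]}&2^5\cdot3^2\cdot5\cdot7&9.22&9.33\\
{[22,25]}&2^5\cdot3^2\cdot5^2\cdot7\cdot11&13.3&14.6\\
{[26,31]}&2^5\cdot3^3\cdot5^2\cdot7\cdot11\cdot13&16.9&17.3\\
{[32,37]}&2\cdot17\cdot M(31)&20.5&21.3\\
{[38,45]}&19\cdot M(37)&23.4&25.3\\
{[46,57]}&7\cdot23\cdot M(45)&28.5&30.6\\
{[58,61]}&29\cdot M(57)&31.9&38.6
\end{array}
$$
\end{proof}

The first step in the next proof is an auxiliary function argument of a standard kind (compare \cite{HS}).

\begin{prop}\label{small}
Keep the notation of Section 3. If $r=0$, then $d>n/6$. If $r\geq1$ and $s=n+1-r-d$ is at least $5d$, then
\begin{equation}\label{smallr}
\frac s2\log5<\frac{2n}3+7r\log n.
\end{equation}
\end{prop}
\begin{proof}
For $0<\xi<1$ the inequality between the arithmetic and geometric means of five numbers gives
$$
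1=4\xi(1-\xi)+(2\xi-1)^2\geq5\,(\xi(1-\xi))^{4/5}\,|2\xi-1|^{2/5}.
$$
Multiply over the zeros of $F$, using $\prod_\xi\xi(1-\xi)\geq L^{-2}$ and $\prod_\xi|2\xi-1|=B/L$. The result is $L\geq5^{d/2}B^{1/5}$. Since $B\geq1$, it follows that
\begin{equation}\label{lower}
L^s\geq\left(5^{s/2}B\right)^d\qquad\text{for every }s\geq5d.
\end{equation}
Together with \eqref{keyr} and Lemma~\ref{sizeM} this proves \eqref{smallr}.

Suppose that $r=0$ and $d\leq n/6$. Then \eqref{lower} applies with $s=n-d$, and \eqref{key0} gives
$$
\log M\geq\frac{n-d}2\log5\geq\frac{5\log5}{12}\,n>0.67\,n.
$$
This contradicts Lemma~\ref{sizeM}.
\end{proof}

Next we recall why a reducible $f_n^{(r)}$ must have a factor of small degree. Let $\delta\in\{0,1\}$ have the parity of $n-r$, and put $g_{n,r}=f_n^{(r)}/(2x-1)^\delta$. This is an even polynomial in $c$ with simple zeros, so it is not divisible by $2x-1$.

\begin{lem}[cf. \cite{Ho}, \cite{Wa}]\label{newton}
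Let $q$ be a prime with $n+r<q<2n$. Exactly $2n+1-q$ zeros of $f_n^{(r)}$ in $\overline{\mathbb Q}_q$ are not integral, and they have valuation $-1/(2n+1-q)$. If $g_{n,r}$ is reducible over $\mathbb Q$, it has an irreducible factor of degree $d$ with
$$
1\leq d\leq q-n-r-1-\delta.
$$
\end{lem}
\begin{proof}
By \eqref{coef} the coefficient of $x^{j-r}$ in $f_n^{(r)}$ has valuation $0$ for $r\leq j\leq q-n-1$ and valuation $1$ for $q-n\leq j\leq n$. So the only sloping side of the Newton polygon has height $1$ and length $2n+1-q$. This gives the first assertion. A nonintegral zero has degree at least $2n+1-q\geq2$ over $\mathbb Q$, and is therefore a zero of $g_{n,r}$. Subtracting $2n+1-q$ from $\deg g_{n,r}=n-r-\delta$ gives the second.
\end{proof}

We will choose $q$ by Breusch's theorem \cite{Breu}, according to which the interval $[y,9y/8]$ contains a prime for every $y\geq48$.

\begin{thm}\label{main}
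For every $m\geq1$ the polynomials $P_{2m}(c)$ and $P_{2m+1}(c)/c$ are irreducible over $\mathbb Q$. In particular, two different Legendre polynomials have no common zero other than $0$.
\end{thm}
\begin{proof}
Suppose that $n\geq2$ and that $g_{n,0}$ is reducible. Let $q$ be the least prime greater than $n$, so that $q<2n$. Lemma~\ref{newton} gives an irreducible factor $F\neq2x-1$ of $f_n$ whose degree satisfies $1\leq d\leq q-n-1-\delta$.

If $n\geq48$, Breusch's theorem with $y=n+1$ gives $d\leq(n+1)/8\leq n/6$. For smaller $n$ the list of primes up to $53$ shows that
$$
q-n-1-\delta\leq\begin{cases}
0&\text{for }2\leq n\leq12,\ n\neq7,8,\\
2&\text{for }13\leq n\leq22,\\
4&\text{for }24\leq n\leq47.
\end{cases}
$$
So unless $n$ is $7$, $8$ or $23$, we have $n\geq13$ and $d\leq n/6$, which contradicts Proposition~\ref{small}.

The three remaining degrees are among the classical cases, and follow from Eisenstein's criterion. If $n=p$ is an odd prime, then $P_p\in\mathbb Z[1/2][c]$ is congruent to $c^p$ modulo $p$ by \eqref{schur}. Its coefficient of $c$ is $\pm2^{1-p}p\binom{p-1}{(p-1)/2}$, which is not divisible by $p^2$. So $P_p/c$ is irreducible. For $n=8$ the coefficient of $x^j$ in $f_8$ is $\pm\binom{8+j}{2j}\binom{2j}j$. It equals $1$ for $j=0$, is even for $j\geq1$, and equals $2\cdot6435$ for $j=8$. So $x^8f_8(1/x)$ is an Eisenstein polynomial at $2$.

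Finally, if $P_n$ and $P_{n'}$ with $n<n'$ have a common nonzero root, then $g_{n,0}$ and $g_{n',0}$ have the same degree, so $n'=n+1$. By \eqref{rec} the root is then a zero of $P_0=1$, which is absurd.
\end{proof}

\begin{thm}\label{ultra}
Let $n\geq2$ and $1\leq r\leq n/(250\log n)$. Then $d^rP_n/dc^r$, divided by $c$ when $n-r$ is odd, is irreducible over $\mathbb Q$.
\end{thm}
\begin{proof}
The hypothesis gives $n\geq250\log2>e^5$, and hence $1\leq r<n/1250$. Choose a prime $q$ with $n+r+1\leq q\leq9(n+r+1)/8<2n$. If $g_{n,r}$ is reducible, Lemma~\ref{newton} gives an irreducible factor of degree $d\leq(n+r+1)/8<0.126\,n$. Then $s=n+1-r-d>0.87\,n>5d$, and \eqref{smallr} yields
$$
0.7\,n<\frac s2\log5<\left(\frac23+\frac7{250}\right)n<0.7\,n,
$$
a contradiction.
\end{proof}

We turn to the Galois group $\Gamma$ of $P_n$ over $\mathbb Q$. Let $m=\lfloor n/2\rfloor$. The nonzero roots of $P_n$ form $m$ pairs $\pm c_1,\dots,\pm c_m$, so $\Gamma$ is a subgroup of the group $C_2\wr S_m$ of signed permutations. Its image $\overline\Gamma$ in $S_m$ is transitive by Theorem~\ref{main}. Put
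$$
K_n=\{(2n+1-q)/2\ :\ q\text{ prime},\ n<q<2n\}.
$$

\begin{prop}[cf. \cite{CH}]\label{cycles}
For each $k\in K_n$ the group $\overline\Gamma$ contains a $k$-cycle, and $\Gamma$ contains an element which preserves every pair and changes exactly $k$ signs. Moreover $\Gamma=C_2\wr S_m$ if the following three conditions hold.
\begin{enumerate}[(A)]
\item For each divisor $b$ of $m$ with $1<b<m$, some $k\in K_n$ has $k>b$ and $b\nmid k$.
\item Some $k\in K_n$ has $2\leq k\leq\max(3,m-3)$.
\item $K_n$ contains an even number, and also an odd number less than $m$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $2k=2n+1-q$, and let $I\subset\Gamma$ be an inertia group at $q$. If $\xi$ is an integral zero of $f_n$, then $f_n'(\xi)$ is a unit by \eqref{wr} with $r=0$, because $q\nmid D_n$. So the integral zeros have distinct residues, and $I$ fixes each of them. By Lemma~\ref{newton} the other $2k$ zeros have valuation $-1/(2k)$, so $I$ permutes them transitively. They are stable under $\xi\mapsto1-\xi$, and thus make up $k$ of the pairs. Since $2k<q$, the order of $I$ is prime to $q$, and hence $I$ is cyclic. A generator is a $2k$-cycle. Its image in $S_m$ is a $k$-cycle, and its $k$-th power changes the signs of these $k$ pairs.

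Suppose that $\overline\Gamma$ preserves a system of blocks of size $b$, and consider a $k$-cycle in $\overline\Gamma$. If it preserves each block, then $k\leq b$. If it moves a block, then that block lies in its support, the support is a union of blocks, and $b\mid k$. So (A) implies that $\overline\Gamma$ is primitive. A primitive group contains the alternating group if it contains a $2$-cycle or a $3$-cycle \cite[Theorem 13.3]{Wi}, or a nontrivial cycle with at least three fixed points \cite[Corollary 1.3]{Jo}. Hence (B) and the even number in (C) give $\overline\Gamma=S_m$.

The kernel of $\Gamma\to S_m$ is now an $S_m$-invariant subspace of $\mathbb F_2^m$. By (C) it contains a vector of odd weight less than $m$. Adding the image of this vector under a suitable transposition gives a vector of weight $2$. So the kernel contains all vectors of even weight and one of odd weight, and it equals $\mathbb F_2^m$.
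\end{proof}

\begin{thm}\label{galois}
For every $n\geq2$ the Galois group of $P_n$ over $\mathbb Q$ is $C_2\wr S_{\lfloor n/2\rfloor}$.
\end{thm}
\begin{proof}
We verify (A), (B) and (C), except for four small values of $n$. Note that a prime $q$ in the interval $J=(n,3n/2]$ gives an element $k>m/2$ of $K_n$, and this exceeds every $b$ occurring in (A).

First let $n\geq2700$. We use three published estimates.
\begin{enumerate}[(i)]
\item $\theta(y)>y(1-1/(2\log y))$ for $y\geq563$ \cite[Theorem 4]{RS}.
\item For $h\in\{3,4,5\}$ and $a$ prime to $h$, the error $|\theta(y;h,a)-y/\varphi(h)|$ is at most $2.072\sqrt y$ for $y\leq10^{10}$ and at most $0.01\,y$ for $y\geq10^{10}$ \cite[Theorems 1 and 2]{RR}. In particular it is at most $y/25$ for $y\geq2700$.
\item An interval of positive reals of length $y>h$ contains at most $2y/(\varphi(h)\log(y/h))$ primes in a given reduced class modulo $h$ \cite[Theorem 2]{MV}.
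\end{enumerate}
Call $\sum\log q$ the mass of a set of primes. By (i) and the bound $\theta(n)<1.04\,n$, the primes in $J$ have mass greater than $0.36\,n$.

Let $h$ be $4$ or an odd prime, and consider the primes of $J$ in one reduced class modulo $h$. If $h\leq5$, their mass is at most $n/4+n/10=0.35\,n$ by (ii). If $7\leq h\leq\sqrt n/2$, there are at most $n/(3\log n)$ of them by (iii). If $h>\sqrt n/2$, there are at most $\sqrt n+1\leq n/(3\log n)$ of them. In the last two cases their mass is at most $n\log(3n/2)/(3\log n)<0.36\,n$. So the primes in $J$ do not all lie in one class modulo $h$.

If (A) failed for some $b$, every prime in $J$ would be congruent to $2n+1$ modulo $2b$. As $2b$ is divisible by $4$ or by an odd prime, this is impossible. By (ii) each odd class modulo $4$ has mass at least $n/4-n/10$ in $J$, so it contains a prime $q\in J$ with $q\geq n+8$. These two primes give elements of $K_n$ of both parities in $[2,m-3]$, which proves (B) and (C).

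Next let $21\leq n<2700$. For each $q$ in the list
$$
29,\ 41,\ 59,\ 71,\ 101,\ 149,\ 197,\ 281,\ 419,\ 617,\ 881,\ 1319,\ 1949,\ 2801
$$
both $q$ and $q+2$ are prime. The least $q>n$ in the list satisfies $q+2\leq3n/2$. So $K_n$ contains two consecutive integers greater than $m/2$, which gives (A). The least $q\geq n+6$ in the list satisfies $q+2\leq2n-3$. So $K_n$ contains two consecutive integers in $[2,m-2]$, which gives (B) and (C).

For $n=4$ and $7\leq n\leq20$ the three conditions can be read from the table
$$
\begin{array}{c|l||c|l||c|l}
n&K_n&n&K_n&n&K_n\\ \hline
4&1,2&11&2,3,5&16&1,2,5,7,8\\
7&1,2&12&1,3,4,6&17&2,3,6,8\\
8&2,3&13&2,4,5&18&3,4,7,9\\
9&1,3,4&14&3,5,6&19&1,4,5,8\\
10&1,2,4,5&15&1,4,6,7&20&2,5,6,9
\end{array}
$$

For $n=2,3$ the assertion is contained in Theorem~\ref{main}. For $n=5$ the prime $q=7$ gives a $4$-cycle in $\Gamma$, as in the proof of Proposition~\ref{cycles}. The splitting field of $8P_5/c=63c^4-70c^2+15$ contains $\sqrt{70}$ and $\sqrt{105}$, so $\Gamma$ is not cyclic, and it has order $8$. For $n=6$ the numbers $c_i^2$ are the roots of $231y^3-315y^2+105y-5$, whose discriminant $2^9\,3^4\,5^2\,7^2$ is not a square. Hence $\overline\Gamma=S_3$, and $1\in K_6$ gives all the sign changes.
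\end{proof}

Theorem~\ref{ultra} also applies to the structure constants of the DJKM algebra. The polynomials denoted $P_{-3,2n-3}(c)$ in \cite{CF} are constant multiples of $dP_{n-1}/dc$, so for $n>2000$ they are irreducible apart from a possible factor $c$.

\end{document}
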